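# Length multiplicities of hyperbolic manifolds: superlinear growth, cusps, and failure in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Masters proved that the length spectrum of a finitely generated non-elementary Kleinian group has unbounded multiplicity. We show that the maximal multiplicity of primitive lengths up to $L$ is at least $cL^{\log_3 4}$, and we prove a similar bound for trace classes in every finitely generated group with a Zariski dense representation in $SL_2(\mathbb C)$. We extend the theorem to all cusped finite-volume hyperbolic orbifolds of every dimension, with the bound $\exp(cL/\log L)$. Finally, we show that it fails for general discrete groups in dimension at least 23. For this we prove that $SL_{12}$-traces separate conjugacy classes in free groups, which disproves a conjecture of Lawton, Louder and McReynolds.

## 1. Introduction

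Let $\Gamma<\operatorname{Isom}(\mathbb H^n)$ be discrete. An *axis* is the axis of a loxodromic element of $\Gamma$. A *primitive closed geodesic* is the $\Gamma$-orbit of an axis $A$. Its length $\ell(A)$ is the least translation length of a loxodromic element of $\Gamma$ with axis $A$. Every such translation length is an integer multiple of $\ell(A)$. Put
$$m_\Gamma(L)=\sup_{\ell\le L}\#\{\text{primitive closed geodesics of length }\ell\}.$$
Two elements of a group lie in the same *trace class* if their traces agree in every representation into $SL_2(\mathbb C)$.

### Previous results

Horowitz [H] found trace classes in free groups containing arbitrarily many conjugacy classes. Randol [R] deduced that hyperbolic surfaces have unbounded length multiplicity. These recursive constructions give power lower bounds on surfaces. The exponents I know are $1/2$, which can be read off from [H, Example 8.2], and $\log2/\log5$ [Bu, §3.7]. I quote both from memory, and nothing below depends on them.

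Masters [M, Theorem 1.2] proved unbounded multiplicity for finitely generated non-elementary Kleinian groups. He deduced it from a theorem on trace classes in finitely generated groups with an infinite irreducible $SL_2(\mathbb C)$-representation [M, Theorem 1.1]. He gives no rate. His construction yields $k+1$ words whose length grows like a tower of exponentials in $k$.

Exponential lower bounds are known for many arithmetic lattices [Mar, Gre, CMRT] and for certain semi-arithmetic surfaces [BCDT]. Without arithmetic hypotheses, the account in [Gre] records unboundedness only in dimensions two and three.

It has been an open question whether Horowitz's phenomenon occurs in $SL_d$ for every $d$; see [LLM] and [K, Problem 10.9]. Lawton, Louder and McReynolds conjectured that it does [LLM, Conjecture 1 and Corollary 1.2].

### New results

Throughout, $\alpha=\log_34=1.2618\ldots$.

**Theorem A.** *Let $\Gamma<\operatorname{Isom}(\mathbb H^n)$ be discrete. Suppose that some non-elementary subgroup of $\Gamma$ preserves a totally geodesic subspace of dimension 2 or 3. (This holds for every non-elementary Kleinian group.) Then there is $c>0$ such that*
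$$m_\Gamma(L)\ge cL^{\alpha}\quad\text{for all large }L.$$
*If $\Gamma<PSL_2(\mathbb C)$, the same bound holds for the number of conjugacy classes sharing some complex length of real part at most $L$.*

**Theorem B.** *Let $\Gamma$ be a finitely generated group with a Zariski dense representation into $SL_2(\mathbb C)$. For all large $L$, some trace class contains at least $L^\alpha/(\log L)^{45}$ pairwise non-conjugate elements of word length at most $L$.*

**Theorem C.** *Let $n\ge2$, and let $\Gamma<\operatorname{Isom}(\mathbb H^n)$ be discrete and non-elementary. Suppose that $\Gamma$ contains an element conjugate to a nontrivial Euclidean translation of the upper half-space. Then*
$$m_\Gamma(L)\ge \exp\left(\Big(\frac{\log 2}{2}-o(1)\Big)\frac{L}{\log L}\right).$$
*In particular, this holds for every non-compact finite-volume hyperbolic $n$-orbifold, arithmetic or not.*

**Theorem D.**

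1. *If two elements of a finitely generated free group have equal traces in every representation into $SL_{12}(\mathbb C)$, then they are conjugate.*
2. *For every $n\ge23$, there is a convex cocompact free group of rank two in $\operatorname{Isom}(\mathbb H^n)$ whose primitive closed geodesics all have different lengths.*

Theorems A and B strengthen Masters's Theorems 1.2 and 1.1 respectively. Theorem D(2) shows that the extra hypotheses in Theorems A and C cannot simply be dropped.

By Theorem D(1) and the Baire category theorem, a single representation into $SL_{12}(\mathbb C)$ separates all conjugacy classes of a free group by trace. This disproves [LLM, Conjecture 1]. By [LLM, Theorem 1.4], it also gives a polynomial bound for the conjugacy separability function of free groups.

I do not claim that the constants $\alpha$, 12 or 23 are optimal. The case of arbitrary *closed* hyperbolic manifolds of dimension at least four is not settled here.

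**Remark on the hypothesis of Theorem B.** An infinite irreducible subgroup of $SL_2(\mathbb C)$ is either Zariski dense or normalizes a maximal torus. The second case must be excluded, in [M, Theorem 1.1] as well. To see this, take the group generated by $d=\operatorname{diag}(2,1/2)$ and $j=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The elements $\pm d^m$ are determined up to conjugacy by their traces. The remaining elements $\pm d^mj$ form at most four conjugacy classes.

## 2. Four choices for three times the length

Write $[x,y]=xyx^{-1}y^{-1}$. Like Horowitz, we iterate a substitution. Ours is
$$g\longmapsto g\,a^m\,g^{-1}a^{m'}g .$$
A recursion of this shape also occurs in Grover's fixed-point quantum search [Gro]. What we use is a fourfold symmetry in $(m,m')$.

Over any field, let
$$a=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad g=\begin{pmatrix}P&Q\\R&S\end{pmatrix}\in SL_2,\qquad z=z(g)=QR,\qquad \pi(g)=PQ .$$
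Thus $PS=1+z$. Put $\mu=\lambda^m$, $\nu=\lambda^{m'}$ and $\delta=(\mu-\mu^{-1})(\nu-\nu^{-1})$. Multiplication gives
$$ga^mg^{-1}=\begin{pmatrix}\mu+z(\mu-\mu^{-1})&-PQ(\mu-\mu^{-1})\\ RS(\mu-\mu^{-1})&\mu^{-1}-z(\mu-\mu^{-1})\end{pmatrix},\tag{1}$$
$$g':=ga^mg^{-1}a^{m'}g=\begin{pmatrix}P\,(\mu\nu+z\delta)&Q\,\big(\nu/\mu+(1+z)\delta\big)\\ R\,\big(\mu/\nu+(1+z)\delta\big)&S\,\big((\mu\nu)^{-1}+z\delta\big)\end{pmatrix}.\tag{2}$$
Therefore
$$z(g')=z\,\big(\nu/\mu+(1+z)\delta\big)\big(\mu/\nu+(1+z)\delta\big).\tag{3}$$
This depends on $g$ only through $z$. It is unchanged when $(m,m')$ is replaced by $(m',m)$ or by $(-m,-m')$.

Fix distinct odd positive integers $e_1,\dots,e_k$. For an array of signs $\varepsilon=(\varepsilon_{ij})$, with $i\in\{1,2\}$ and $1\le j\le k$, define exponents by the following table.

| $(\varepsilon_{1j},\varepsilon_{2j})$ | $(+,+)$ | $(-,+)$ | $(-,-)$ | $(+,-)$ |
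|---|---|---|---|---|
| $(m_j,m_j')$ | $(e_j,2e_j)$ | $(2e_j,e_j)$ | $(-e_j,-2e_j)$ | $(-2e_j,-e_j)$ |

In the free group on $a,b$, define $4^k$ words $w_\varepsilon$ by
$$g_0=b,\qquad g_j=g_{j-1}a^{m_j}g_{j-1}^{-1}a^{m_j'}g_{j-1},\qquad w_\varepsilon=[a,\,g_kag_k^{-1}].$$
Since $|g_j|\le3|g_{j-1}|+3e_j$, we have
$$|w_\varepsilon|\le 4+4\cdot3^k\Big(1+\sum_{j=1}^k3^{1-j}e_j\Big).\tag{4}$$
This is always at most $12\cdot3^k\max_j e_j$. For $e_j=2j-1$ it is at most $20\cdot3^k$.

**Lemma 1.** *All the $w_\varepsilon$ lie in one trace class.*

*Proof.* Diagonalizable matrices are dense in $SL_2(\mathbb C)$, so we may assume that $a$ is diagonal. By (3) and induction, $z_k=z(g_k)$ is independent of $\varepsilon$. Every $h\in SL_2$ satisfies $\operatorname{tr}[a,h]=2-(\lambda-\lambda^{-1})^2h_{12}h_{21}$. Hence (1) gives
$$\operatorname{tr}w_\varepsilon=2+(\lambda-\lambda^{-1})^4z_k(1+z_k).\qquad\square$$

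To distinguish the words we use an idea of Masters: find representations in which some words are trivial and the others are nontrivial unipotents. Put
$$f_{1,+}=X^3-X+1,\qquad f_{1,-}=X^3-X^2+1,\qquad f_{2,\pm}=X^2\pm X-1,$$
$$a_\lambda=\operatorname{diag}(\lambda,\lambda^{-1}),\qquad b_1=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b_2=\begin{pmatrix}1&1\\-1&0\end{pmatrix}.$$
None of the four polynomials vanishes at $0$ or $1$, in any field.

**Lemma 2.** *Over any field, let $\lambda\ne0$ and $t=\lambda^2\ne1$. For $i=1,2$, the matrix $w_\varepsilon(a_\lambda,b_i)$ is trivial in $PSL_2$ if and only if*
$$\prod_{j=1}^kf_{i,\varepsilon_{ij}}(t^{e_j})=0.$$

*Proof.* By (2), each of the conditions $R=0$ and $S=0$ passes from $g$ to $g'$. So all the $g_j$ have $R=0$ and $z=0$ when $i=1$, and they all have $S=0$ and $z=-1$ when $i=2$. Again by (2),
$$\pi(g')=\pi(g)\cdot\begin{cases}t^{m+m'}-t^m+1&(z=0),\\ 1+t^{m'-m}-t^{-m}&(z=-1).\end{cases}$$
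Substituting the four columns of the table shows that the factor at step $j$ is $f_{i,\varepsilon_{ij}}(t^{e_j})$, up to sign and a power of $t$. Also $\pi(b_i)=1$.

By (1), $h=g_kag_k^{-1}$ is upper triangular, with $h_{12}=-(\lambda-\lambda^{-1})\pi(g_k)$. Hence $[a,h]$ is upper unitriangular with corner entry $(t-1)h_{11}h_{12}$. This entry vanishes exactly when $\pi(g_k)=0$. $\square$

**Lemma 3.** *For fixed $i$, no two of the $2k$ polynomials $f_{i,\pm}(t^{e_j})$ have a common complex root.*

*Proof.* The polynomial $f_{1,+}$ has one real root $-\theta$, where $\theta>1$, and two complex roots of modulus $\theta^{-1/2}$. The roots of $f_{1,-}$ are their reciprocals. So at a root of $f_{1,\pm}(t^e)$, the number $\log_\theta|t|$ is $\pm1/e$ or $\mp1/(2e)$. Since $e$ is odd, this number determines both $e$ and the sign.

The roots of $f_{2,\pm}$ have moduli $\phi$ and $\phi^{-1}$, where $\phi$ is the golden ratio. So $|t|$ determines $e$. Finally, $f_{2,+}-f_{2,-}=2X$, so $f_{2,+}$ and $f_{2,-}$ have no common root. $\square$

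**Proposition 4.** *In the free group, each $w_\varepsilon$ is nontrivial and is not a proper power. If $\varepsilon\ne\varepsilon'$, then $w_\varepsilon$ is not conjugate to $w_{\varepsilon'}^{\pm1}$.*

*Proof.* Lemma 2 with transcendental $t$ gives nontriviality. A nontrivial commutator in a free group is never a proper power, by a theorem of Schützenberger [S].

Suppose $\varepsilon_{ij}\ne\varepsilon'_{ij}$, and take $t\in\mathbb C$ with $f_{i,+}(t^{e_j})=0$. By Lemmas 2 and 3, exactly one of the two words becomes trivial in $PSL_2(\mathbb C)$. $\square$

## 3. Proof of Theorem A

Let $V$ be the invariant subspace. The given subgroup contains two loxodromic elements with no common fixed point. By ping-pong, suitable high even powers $a,b$ of them freely generate a convex cocompact group $F$.

The axes of $F$ lie in $V$. The group $F$ acts on $V$ preserving orientation, hence through a homomorphism to $PSL_2(\mathbb C)$. Since $F$ is free, this homomorphism lifts to $SL_2(\mathbb C)$.

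Take $e_j=2j-1$. By Lemma 1, the $4^k$ elements $w_\varepsilon\in F$ have the same translation length $\ell_k$. By (4) and the triangle inequality, $\ell_k\le C3^k$, with $C$ independent of $k$. Let $A_\varepsilon$ be the axis of $w_\varepsilon$.

We pass from $F$ to $\Gamma$ by the standard counting argument for quasiconvex subgroups (compare [GMRS]). Choose a compact set $K$ such that $FK$ contains all axes of $F$, and let
$$N=\#\{\gamma\in\Gamma:\gamma K\cap K\neq\emptyset\}<\infty.$$

$(*)$ *For each $x\in\mathbb H^n$, the set $\{\gamma\in\Gamma:\gamma x\in FK\}$ consists of at most $N$ cosets $F\gamma$.*

Indeed, each such coset has a representative $\gamma$ with $\gamma x\in K$. Any two such representatives $\gamma,\gamma_0$ satisfy $\gamma\gamma_0^{-1}K\cap K\ne\emptyset$.

The stabilizer of $A_\varepsilon$ in $F$ is infinite cyclic, and by Proposition 4 it is generated by $w_\varepsilon$. The same proposition then shows that the $A_\varepsilon$ lie in distinct $F$-orbits.

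*A $\Gamma$-orbit contains at most $N$ of the $A_\varepsilon$.* Suppose $A_\varepsilon=\gamma_\varepsilon A$ for several $\varepsilon$. The cosets $F\gamma_\varepsilon$ are distinct, so the claim follows from $(*)$ applied to a point of $A$.

*The integer $\ell_k/\ell(A_\varepsilon)$ is at most $N$.* Let $\gamma\in\Gamma$ translate along $A_\varepsilon$ by $\ell(A_\varepsilon)$. By $(*)$, two of the cosets $F,F\gamma,\dots,F\gamma^N$ coincide. So $\gamma^d\in F$ for some $1\le d\le N$. Then $\gamma^d$ is a nonzero power of $w_\varepsilon$, and therefore $d\,\ell(A_\varepsilon)\ge\ell_k$.

We obtain at least $4^k/N$ primitive closed geodesics, with lengths in $\{\ell_k,\ell_k/2,\dots,\ell_k/N\}$. Hence
$$m_\Gamma(C3^k)\ge4^k/N^2\quad\text{for all }k,$$
which proves the first assertion.

If $\Gamma<PSL_2(\mathbb C)$, take $V=\mathbb H^3$. The $w_\varepsilon$ then represent at least $4^k/N$ conjugacy classes of $\Gamma$ with the same trace, and so with the same complex length. $\square$

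## 4. Proof of Theorem B

We carry out the tests of Lemma 2 in $2k$ finite quotients, each of size polynomial in $k$.

**Step 1: finite quotients.** This step follows the method of Long and Reid [LR]. By Dickson's classification [D], every proper subgroup of $PSL_2(\mathbb F_p)$, for $p\ge7$ prime, is metabelian or isomorphic to $S_4$ or $A_5$. It therefore satisfies the law $W=1$, where
$$W=[[x_1,x_2],[x_3,x_4]]^{60}.$$

Let $\rho$ be the given representation. The law $W^2=1$ fails in $SL_2(\mathbb C)$, which contains free groups of rank four. By Zariski density, some value $h\in\Gamma$ of $W$ has $\rho(h)^2\ne I$.

Consider the $\mathbb Q$-algebra generated by the entries of $\rho(\Gamma)$ and the inverse of a nonzero entry of $\rho(h)^2-I$. It is finitely generated, so its quotient by a maximal ideal is a number field $E$. This gives a representation $\Gamma\to SL_2(E)$ in which $h^2$ is nontrivial. Enlarge $E$ so that it is Galois over $\mathbb Q$ and contains algebraic integers $\xi_1,\xi_2$ with $f_{i,+}(\xi_i^2)=0$.

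For all but finitely many primes $p\ge7$ that split completely in $E$, reduction gives a homomorphism $\Gamma\to PSL_2(\mathbb F_p)$ in which $h$ survives. Such a homomorphism is onto. Call these primes *good*. By Chebotarev's theorem, they have positive natural density among the primes.

**Step 2: choice of primes.** Let $k$ be large, and choose distinct primes $e_1,\dots,e_k$ in $(k,k^2)$. There are at least $ck^5/\log k$ good primes $p\le k^5$, for some constant $c>0$.

The pairs of polynomials in Lemma 3 give at most $4k^2$ resultants, all of them nonzero integers. Each Sylvester matrix has at most $6k^2$ rows, each of norm $\sqrt3$. By Hadamard's inequality, each resultant has absolute value at most $3^{3k^2}$. So only $O(k^4)$ primes divide any of these resultants. Moreover, for each $j$, at most $k^4$ primes $p\le k^5$ satisfy $p\equiv1\pmod{e_j}$.

We can therefore choose $2k$ distinct good primes $p_{ij}\le k^5$ that divide none of the resultants and satisfy $e_j\nmid p_{ij}-1$.

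The $e_j$-th power map is bijective on $\mathbb F_{p_{ij}}^\times$. Choose $\lambda_{ij}$ whose $e_j$-th power is the reduction of $\xi_i$. Then $t=\lambda_{ij}^2$ is a root of $f_{i,+}(t^{e_j})$, and of none of the other $2k-1$ polynomials with the same $i$. By Lemma 2,
$$w_\varepsilon(a_{\lambda_{ij}},b_i)=1\text{ in }PSL_2(\mathbb F_{p_{ij}})\iff\varepsilon_{ij}=+.\tag{5}$$

**Step 3: short simultaneous lifts.** Let $G_1,\dots,G_s$, with $s\ge2$, be the quotients belonging to distinct good primes at most $Y$. We claim that every element of $\prod G_l$ is the image of an element of $\Gamma$ of length at most $4s^3Y^6$. We use a familiar commutator argument (compare [BS]).

The $G_l$ are non-isomorphic simple groups, so Goursat's lemma shows that $\Gamma\to G_l\times G_{l'}$ is onto for $l\ne l'$. This product has order at most $Y^6$, so each of its elements has a preimage of length at most $Y^6$. That proves the case $d=0$ of the following statement:

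> If $l\notin J$, $|J|\le2^d$ and $g\in G_l$, then some $\gamma\in\Gamma$ of length at most $4^dY^6$ maps to $g$ in $G_l$ and to $1$ in $G_{l'}$ for all $l'\in J$.

For the inductive step, split $J$ into two sets $J',J''$ of size at most $2^{d-1}$. Every element of $PSL_2(\mathbb F_p)$, $p\ge7$, is a commutator [T], so write $g=[g',g'']$. Take $\gamma=[\gamma',\gamma'']$, where $\gamma'$ works for $(g',J')$ and $\gamma''$ works for $(g'',J'')$.

Now choose $d$ with $s\le2^d<2s$, and multiply one such element for each $l$. This proves the claim.

**Step 4: conclusion.** Apply Step 3 with $s=2k$ and $Y=k^5$. We obtain $a,b\in\Gamma$ of length at most $32k^{33}$ that map to $a_{\lambda_{ij}},b_i$ in $PSL_2(\mathbb F_{p_{ij}})$ for all $i,j$.

By (5), the $4^k$ elements $w_\varepsilon(a,b)$ are pairwise non-conjugate. By Lemma 1, they lie in one trace class. By (4), their lengths are at most $384k^{35}3^k$.

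Take the largest $k$ for which this bound is at most $L$. Then $4^k\ge c'L^\alpha/(\log L)^{35\alpha}$ for a constant $c'>0$. Since $35\alpha<45$, the theorem follows. $\square$

## 5. Proof of Theorem C

By Bieberbach's theorem, every cusp subgroup of a lattice contains a nontrivial translation. So the last assertion follows from the first.

Work in the upper half-space, and let $u\in\Gamma$ be the translation $x\mapsto x+\xi$. Since $\Gamma$ is non-elementary, some $\Gamma$-conjugate $v$ of $u$ has a different fixed point, which we may take to be $0$. Let $J$ be inversion in the unit sphere. Then $JvJ$ is a translation $x\mapsto x+\eta$, with $\eta\neq0$.

**Equal lengths.** Conjugating by the dilation $x\mapsto jx$ multiplies $\xi$ by $j$ and divides $\eta$ by $j$. So for positive integers $i,j$, the element $u^iv^j$ is conjugate in $\operatorname{Isom}(\mathbb H^n)$ to $u^{ij}v$. Fix a base point $o$. All the $u^iv^j$ with $ij=M$ have the same translation length $\ell$, and
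$$\ell\le d(o,u^Mo)+d(o,vo)\le2\log M+C.\tag{6}$$
These elements are distinct, because $u^iv^j(0)=i\xi$.

**Position of the axes.** Choose an integer $m_0\ge3/\min(|\xi|,|\eta|)$, and suppose $i,j\ge m_0$. In the sphere at infinity, put
$$B=\{|x|\le1/2\},\qquad B'=J(B)=\{|x|\ge2\}\cup\{\infty\}.$$
Then $u^{\pm i}$ maps $B$ into the interior of $B'$, and $v^{\pm j}$ maps $B'$ into the interior of $B$. So $u^iv^j$ maps $B'$ into its interior, and its inverse maps $B$ into its interior. Hence $u^iv^j$ is loxodromic, with one fixed point in each ball.

Since $B$ and $B'$ are compact and disjoint, all these axes meet one closed ball $K$ about $o$. Its radius $r$ is independent of $i$ and $j$.

**Counting.** Let $N=\#\{\gamma\in\Gamma:d(o,\gamma o)\le2r+1\}$. Let $A$ be the axis of one of the $u^iv^j$ with $ij=M$ and $i,j\ge m_0$. We make three observations.

* *At most $N(\ell+1)$ translates of $A$ meet $K$.* Modulo its stabilizer, $A$ is covered by at most $\ell+1$ unit segments. For each such segment $I$, at most $N$ elements $\gamma$ satisfy $\gamma I\cap K\ne\emptyset$, because the points $\gamma^{-1}o$ are within $2r+1$ of each other.
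* *Each such translate is the axis of at most $2N$ elements of translation length $\ell$.* Two such elements that translate in the same direction differ by an element fixing a point of $K$.
* *We have $\ell(A)\ge1/N$.* Otherwise, take $\gamma$ translating along $A$ by $\ell(A)$. The $N+1$ elements $1,\gamma,\dots,\gamma^N$ would all move $o$ by at most $2r+1$.

Let $M$ be the product of the first $k$ primes. It has at least $2^k-2m_0$ factorizations $M=ij$ with $i,j\ge m_0$. By the first two observations, these give at least $(2^k-2m_0)/(2N^2(\ell+1))$ primitive closed geodesics. By the third, their lengths have the form $\ell/d$ for integers $1\le d\le N\ell$. So whenever $\ell\le L$,
$$m_\Gamma(L)\ge\frac{2^k-2m_0}{2N^3L(L+1)}.$$

By the prime number theorem, $\log M\sim k\log k$. So (6) allows us to take $k=(\tfrac12-o(1))L/\log L$. $\square$

## 6. Proof of Theorem D

### 6.1 Reconstructing a cyclic word

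The following lemma is due to Grünbaum and Moore [GM]; see also Pebody [P]. We include a proof.

**Lemma 5.** *Let $f,g:\mathbb Z/N\to\mathbb Q$ satisfy*
$$\sum_if(i+s_1)\cdots f(i+s_k)=\sum_ig(i+s_1)\cdots g(i+s_k)$$
*for all $1\le k\le6$ and all $s_1,\dots,s_k\in\mathbb Z/N$. Then $g$ is a translate of $f$.*

*Proof.* Let $\zeta$ be a primitive $N$-th root of unity, and put $\hat f(j)=\sum_if(i)\zeta^{ij}$. Taking Fourier transforms in $s_1,\dots,s_k$ gives
$$\hat f(j_1)\cdots\hat f(j_k)=\hat g(j_1)\cdots\hat g(j_k)\quad\text{whenever }k\le6\text{ and }j_1+\dots+j_k=0.$$
The case $(j,-j)$ shows that $\hat f$ and $\hat g$ have the same support $\Sigma=-\Sigma$. On $\Sigma$, put $\varphi=\hat g/\hat f$. Then $\varphi(-j)=\varphi(j)^{-1}$. Moreover $\prod\varphi(j_l)=1$ for every list of at most six elements of $\Sigma$ with sum zero. So
$$\Phi(j_1+\dots+j_k)=\varphi(j_1)\cdots\varphi(j_k)\qquad(0\le k\le3,\ j_l\in\Sigma)$$
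is well defined on the set of sums of at most three elements of $\Sigma$.

For $d\mid N$, let $C_d$ be the subgroup of order $d$ and let $U_d$ be its set of generators. Since $f$ is rational, Galois conjugation shows that $\Sigma$ is a union of sets $U_d$.

Suppose $U_d\subset\Sigma$, and identify $C_d$ with $\mathbb Z/d$. Modulo an odd prime power, every residue is a sum of two units. Modulo a power of $2$, every even residue is. By the Chinese remainder theorem, $x\in C_d$ is a sum of two elements of $U_d$ unless $d$ is even and $x$ is odd. In that case it is a sum of three.

Thus $\Phi$ is defined on $C_d$. For $x\in C_d$ and $j\in U_d$, at least one of $x$ and $x+j$ is a sum of two elements of $U_d$. So the identity $\Phi(x+j)=\Phi(x)\varphi(j)$ follows from a zero sum with at most $2+3+1=6$ terms. Since $j$ generates $C_d$, the restriction of $\Phi$ to $C_d$ is a character. Write it as $x\mapsto\zeta^{\sigma_dx}$, with $\sigma_d\in\mathbb Z/d$.

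Any two of these characters agree on $C_d\cap C_{d'}$, so $\sigma_d\equiv \sigma_{d'}\pmod{\gcd(d,d')}$. Hence there is an integer $\sigma$ with $\sigma\equiv \sigma_d\pmod d$ for all the relevant $d$. Then $\hat g(j)=\zeta^{\sigma j}\hat f(j)$ for every $j$, so $g(i)=f(i-\sigma)$. $\square$

Let $u=u_0\cdots u_{N-1}$ be a word in a finite alphabet $\mathcal X$. Given matrices $(M_x)_{x\in\mathcal X}$, write $M(u)=M_{u_0}\cdots M_{u_{N-1}}$. Indices of letters are read modulo $N$.

**Lemma 6.** *Let $u,v$ be words of the same length $N\ge1$. If $\operatorname{tr}M(u)=\operatorname{tr}M(v)$ for all complex $6\times6$ matrices $M_x$, then $v$ is a cyclic permutation of $u$.*

*Proof.* Padding with zeros gives the same identity for $k\times k$ matrices, for each $k\le6$. For functions $f_1,\dots,f_k:\mathcal X\to\mathbb Q$, take
$$M_x=\Big(I+y\sum_{l=1}^kf_l(x)E_{l-1,l}\Big)\operatorname{diag}(d_1,\dots,d_k).$$
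Here $y,d_1,\dots,d_k$ are variables, and the $E_{l-1,l}$ are matrix units with indices modulo $k$.

Expand $\operatorname{tr}M(u)$ as a sum over closed walks on $\mathbb Z/k$. At step $i$, a walk either stays at $l$, with weight $d_l$, or advances from $l-1$ to $l$, with weight $yf_l(u_i)d_l$. A walk with exactly $k$ advances goes round the cycle once. It is determined by the step $i$ at which it advances to $1$, together with the cyclic gaps $n_1,\dots,n_k\ge1$ between successive advances. These gaps sum to $N$. So the coefficient of $y^kd_1^{n_1}\cdots d_k^{n_k}$ is
$$\sum_{i\in\mathbb Z/N}f_1(u_i)\,f_2(u_{i+n_1})\cdots f_k(u_{i+n_1+\dots+n_{k-1}}).$$

These sums therefore agree for $u$ and $v$. Fix an injection $\iota:\mathcal X\to\mathbb Z$, and take each $f_l$ to be a positive power of $\iota$. The powers account for repetitions among the shifts $s_1,\dots,s_k$ in Lemma 5. That lemma now applies to $i\mapsto\iota(u_i)$ and $i\mapsto\iota(v_i)$. $\square$

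### 6.2 Proof of Theorem D(1)

Let $\mathcal X$ consist of the free generators and their inverses. Choose distinct lines $\Lambda_x\subset\mathbb C^2$, one for each $x\in\mathcal X$. Let $\Pi_x$ be the projection onto $\Lambda_x$ with kernel $\Lambda_{x^{-1}}$. Then $\Pi_x+\Pi_{x^{-1}}=I$ and $\Pi_x\Pi_{x^{-1}}=0$.

Choose arbitrary matrices $M_x\in SL_6(\mathbb C)$, with **no relation imposed between $M_x$ and $M_{x^{-1}}$**. For $t\in\mathbb C^\times$, put
$$\rho_t(x)=t\,\Pi_x\otimes M_x+t^{-1}\,\Pi_{x^{-1}}\otimes (M_{x^{-1}})^{-1}.$$
Then $\rho_t(x)\rho_t(x^{-1})=I$ and $\det\rho_t(x)=1$. So $\rho_t$ is a representation of the free group into $SL_{12}(\mathbb C)$.

If $u$ is cyclically reduced of length $N\ge1$, then
$$\operatorname{tr}\rho_t(u)=c(u)\operatorname{tr}M(u)\,t^N+(\text{lower powers of }t),\qquad c(u)=\operatorname{tr}(\Pi_{u_0}\cdots\Pi_{u_{N-1}}).$$
Write $\Pi_x=q_x\psi_x$, where $q_x$ is a column vector spanning $\Lambda_x$ and $\psi_x$ is a row vector. Then $\psi_xq_y=0$ only when $y=x^{-1}$. Since $u$ is cyclically reduced,
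$$c(u)=\prod_i\psi_{u_i}q_{u_{i+1}}\ne0.$$

Now let $u,v$ be cyclically reduced words with the same traces in all $SL_{12}(\mathbb C)$-representations. Take all $M_x=I$. Comparing degrees in $t$ shows that $u$ and $v$ have the same length, which we may assume is positive. Comparing leading coefficients gives $c(u)=c(v)$. Hence
$$\operatorname{tr}M(u)=\operatorname{tr}M(v)\quad\text{for all choices of }M_x\in SL_6(\mathbb C).$$

Take one $M_x$ equal to $\operatorname{diag}(2,\frac12,1,1,1,1)$ and the others equal to $I$. This shows that each letter occurs equally often in $u$ and $v$. The identity therefore extends to $GL_6(\mathbb C)$ by scaling, and then to all $6\times6$ matrices by continuity. By Lemma 6, $u$ and $v$ are conjugate. $\square$

### 6.3 From traces to lengths

Let $F_2$ be the free group of rank two, and let $\mathcal R$ be the coordinate ring of $\operatorname{Hom}(F_2,SL_{12}(\mathbb C))=SL_{12}(\mathbb C)^2$. For $w\in F_2$, put $\chi_w(T)=\det(T-\rho(w))\in\mathcal R[T]$.

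**Lemma 7.** *If $w\ne1$, then $\chi_w$ is irreducible over the fraction field of $\mathcal R$.*

*Proof.* Let $\psi$ be a monic irreducible factor. Its coefficients lie in $\mathcal R$, because $\mathcal R$ is integrally closed. Simultaneous conjugation by $SL_{12}(\mathbb C)$ permutes the finitely many such factors. This group has no proper subgroup of finite index, so it fixes $\psi$.

Restrict to the block diagonal representations $\rho_1\oplus\dots\oplus\rho_6$, with $\rho_i:F_2\to SL_2(\mathbb C)$. They form a product of copies of $SL_2(\mathbb C)$, whose coordinate ring $\mathcal R_0$ is an integrally closed domain. The units of $\mathcal R_0$ are constant. Indeed, a nowhere vanishing regular function is constant on each coset of a unipotent one-parameter subgroup, and these subgroups generate the group.

Over $\mathcal R_0$ we have
$$\chi_w=\prod_{i=1}^6(T^2-\tau_iT+1),\qquad\tau_i=\operatorname{tr}\rho_i(w).$$
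Each $\tau_i$ is nonconstant, as one sees by comparing the trivial representation with a Schottky representation. So the six factors are distinct. They are also irreducible over the fraction field of $\mathcal R_0$. A root and its inverse would both be integral over $\mathcal R_0$, so the root would be a unit, and $\tau_i$ would be constant.

The restriction of $\psi$ is therefore the product of a nonempty set of these factors. Permutations of the blocks are conjugations by elements of $SL_{12}(\mathbb C)$, so this set is invariant under all permutations. Hence $\deg \psi=12$. $\square$

*Proof of Theorem D(2).* Let $u,v\in F_2$ be nontrivial, with $u$ not conjugate to $v^{\pm1}$. By part (1), $\chi_u$ differs from both $\chi_v$ and $\chi_{v^{-1}}$. By Lemma 7, its resultant with $\chi_v\chi_{v^{-1}}$ is a nonzero element of $\mathcal R$. So there is a representation $\rho:F_2\to SL_{12}(\mathbb C)$ for which $\rho(u)$ shares no eigenvalue with $\rho(v)$ or $\rho(v)^{-1}$.

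The sum $\rho\oplus\rho^*$ of $\rho$ and its dual takes values in $SO_{24}(\mathbb C)$. In this representation, $u$ and $v$ have no common eigenvalue. So the resultant $r_{u,v}$ of their characteristic polynomials is a nonzero regular function on $SO_{24}(\mathbb C)^2$.

The connected group $G=SO_0(23,1)=\operatorname{Isom}^+(\mathbb H^{23})$ is Zariski dense in its complexification $SO_{24}(\mathbb C)$. Hence $r_{u,v}$ is a nonzero real-analytic function on $G^2$, and its zero set has measure zero.

By ping-pong, there is a nonempty open set of pairs in $G^2$ that freely generate convex cocompact groups. Choose such a pair outside the countably many zero sets of the $r_{u,v}$.

A loxodromic element of $G$ with translation length $\ell$ has $e^\ell$ as an eigenvalue. So in the chosen group, two nontrivial elements with the same translation length are conjugate up to inversion. In particular, distinct primitive closed geodesics have distinct lengths. For $n>23$, extend the action along a totally geodesic inclusion $\mathbb H^{23}\subset\mathbb H^n$. $\square$
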